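# Rigid Artinian algebras exist, and Murphy's law holds for Hilbert schemes of points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a commutative Artinian local algebra $A\neq k$ with $T^1(A)=0$, that is, a rigid zero-dimensional singularity. The same construction shows that every singularity type occurs in the deformation spaces of Artinian algebras, and hence on Hilbert schemes of points, in characteristic different from 2.

## 1. Introduction

Manetti and Meazzini [MM] show that, in characteristic zero, the deformations of a separated scheme are controlled by the DG Lie algebra of derivations of a resolvent. We ask which deformation problems actually occur, already for schemes with one point. For a quotient $A=P/I$ of a polynomial ring, the first-order deformations form the space
$$T^1(A)=\operatorname{coker}\bigl(\operatorname{Der}_k(P,A)\to\operatorname{Hom}_P(I,A)\bigr).$$
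The algebra is *rigid* if $T^1(A)=0$.

It is a classical question whether a rigid Artinian local algebra other than $k$ exists; see [H, St, A]. Rigid singularities exist in higher dimension [Sc]. In dimension zero, there are graded algebras for which the negative part of $T^1$ vanishes [IE, Sh, J1], and Aleksandrov [A] excludes rigidity for Gorenstein algebras and almost complete intersections. To my knowledge no rigid example was known.

**Theorem A.** *Over every algebraically closed field of characteristic $\ne2$ there is a graded Artinian algebra $A=k\oplus A_1\oplus A_2\oplus A_3$, generated by $A_1\neq0$, with $T^1(A)=0$.*

Thus some Hilbert scheme of points has a generically smooth component whose general members are all isomorphic to one fat point.

The second question is whether Hilbert schemes of points satisfy Vakil's Murphy's law [V]. Erman [E] proved it for Hilbert function strata. Jelisiejew [J2] proved it *up to retraction*, for $\mathbb A^{16}_{\mathbb Z}$. We remove the retraction, working over a field and in unbounded embedding dimension.

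**Theorem B.** *Let $k=\overline{\mathbb Q}$ or $\overline{\mathbb F}_p$ with $p$ odd. Let $y$ be a closed point of a $k$-scheme $Y$ of finite type. There is an Artinian local $k$-algebra whose miniversal deformation ring $\mathcal R$ satisfies*
$$\mathcal R[[s_1,\dots,s_a]]\cong\widehat{\mathcal O}_{Y,y}[[t_1,\dots,t_b]]$$
*for some $a,b$.*

Embedded deformations are smooth over abstract ones, so this singularity type occurs on the Hilbert scheme of points of some $\mathbb A^n_k$.

**Method.** The algebra is defined by a vector-valued cubic form, assembled from copies of one generic sparse tensor (§2). The copies cannot deform into each other (§3). They are indexed by a configuration of points and lines, which also fixes the moduli of the tensor itself (§§4–5). The configuration uses the constructions of von Staudt and Mnëv, as in [V, LV]. The support arguments are inspired by computations for Stanley–Reisner rings [AC]. The resulting algebras are extremely large.

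Since $T^1$ commutes with field extension, we assume throughout that $k$ is as in Theorem B.

## 2. A generic sparse tensor

### The cube

Fix a large even integer $d$, and let $\Gamma$ be the graph of the $d$-cube. Write $p\sim q$ for adjacency, and $N[p]$ for $p$ together with its neighbours. Two vertices are *far* if their distance is at least 2. If $p\sim q$, then $N[p]\cap N[q]=\{p,q\}$. If $p,q$ are far, this intersection has at most two vertices and contains no edge.

A vertex set $\mathcal N$ is *thin* if $|\mathcal N|\le2d+2$ and each vertex outside it has at most four neighbours in it. The sets $N[p]\cup N[q]$ and $N[p]\cup\{q\}$ are thin, as are sets of size at most 2.

The complement of a thin set contains a square and is connected. Indeed, each component has minimum degree at least $d-4$, hence at least $2^{d-4}$ vertices. A component with at most $2^{d-1}$ vertices would have at least $2^{d-4}>d|\mathcal N|$ boundary edges, by the edge-isoperimetric inequality.

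Put $g_{pp}=1$, and $g_{pq}=(-1)^{p_1+\dots+p_{i-1}}$ for an edge in direction $i$. The product of these signs around each square is $-1$.

### Forms

Set
$$S=k^{36d},\qquad V_p=W_p=k^{30},\qquad V=\bigoplus_pV_p,\qquad W=\bigoplus_pW_p,\qquad \mathcal B=\operatorname{Hom}(V\otimes W,S).$$
Let $\mathcal E\subset\mathcal B$ consist of the forms $m$ such that

- $m(V_p,W_q)=0$ for far $p,q$;
- $m(y,z)=g_{pq}m(z,y)$ for $y\in V_p$, $z\in V_q$, $q\in N[p]$.

Thus $\mathcal E$ is the annihilator of a subspace $J\subset V\otimes W$. When working on an edge $pq$, we identify $V_p\oplus V_q$ with $W_p\oplus W_q$ by $(1,g_{pq})$. Forms in $\mathcal E$ are then symmetric on this space.

Let $\Sigma$ be the variety of pairs $(y,\delta)\in V\times\mathcal E$ such that all components $y_p$ are nonzero and $\delta(y,\cdot)=0$. It is a vector bundle over an open subset of $V$. The off-diagonal blocks of $\delta$ can be prescribed arbitrarily.

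Let $\mathcal P$ be the irreducible variety parametrizing:

- for each $p$, twenty forms in $\mathcal E$ supported on $N[p]\times N[p]$;
- three points $(y_a,\delta_a)\in\Sigma$;
- eleven further forms in $\mathcal E$, called *ordinary*.

Regard the twenty forms as a basis of a space $U_p$, and the last fourteen forms as a basis of a space $B$. Put $U_0=\bigoplus U_p$ and $U=U_0\oplus B$. The spaces $U,V,W$ have *colours* $1,2,3$. Write $\Phi(u,y,z)=u(y,z)$, with the arguments in any order. Vectors in $U_p,V_p,W_p$ are *local*, and are *located at* $p$.

### Words and codes

For $U'=U_0\oplus B'$ with $B'\subset B$, define the spaces of *words*
$$\hat Q_1=(V\otimes W)/J=\bigoplus_p\operatorname{Sym}^2V_p\ \oplus\ \bigoplus_{pq}V_p\otimes V_q,$$
$$\hat Q_3(U')=\bigoplus_p(U_p\oplus B')\otimes V_p\ \oplus\ \bigoplus_{pq}(U_p\otimes V_q\oplus U_q\otimes V_p).$$
Define $\hat Q_2(U')$ likewise, with $W$ in place of $V$. The product of two vectors of different colours is a word of the third colour. It is zero for vectors at far vertices.

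A *module* $M$ is one of the following: $U'$ with words $\hat Q_1$; $V$ with words $\hat Q_2(U')$; or $W$ with words $\hat Q_3(U')$. Through $\Phi$, a word defines a map $M\to S$, its *codeword*. The codewords form the *code* $Q_M$, also written $Q_1$, $Q_2(U')$ or $Q_3(U')$.

A word $\omega$ has vertex parts $\omega^p$, with support $N[p]$, and edge parts $\omega^{pq}$, with support $\{p,q\}$. A word is *supported in* $\mathcal N$ if all its nonzero parts are. A codeword is *supported in* $\mathcal N$ if it vanishes on $M_p$ for all $p\notin\mathcal N$.

For an edge $e=pq$, regard $\omega_e=\omega^p+\omega^q+\omega^{pq}$ as a quadric in the polynomial ring on $U_p\oplus U_q\oplus B\oplus V_p\oplus V_q$. In this ring put
$$R_e=(U_p\oplus U_q\oplus B)V_pV_q\ \oplus\ U_pV_q^2\ \oplus\ U_qV_p^2 .$$
Evaluation maps $R_e$ to $S$, and $\dim R_e$ is independent of $d$. If $\omega$ is supported in $N[p]$ and $c$ is located at $q$, then the value of $\omega$ at $c$ is the image of $c\,\omega_e\in R_e$.

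A *cocycle* is a trilinear map $G:M\times M'\times M''\to S$ on three modules with the following property. Inserting into any two slots

- a pair of vectors at far vertices, or
- any pair of vectors of the same colour, or
- an element of $J$, if the two colours are 2 and 3,

gives a codeword in the remaining slot. A slot is *full* if every insertion into the other two slots gives a codeword in it.

**Proposition 1.** *A general point of $\mathcal P$ has the following properties.*

- **(G1)** *For any three distinct edges, $R_e\oplus R_{e'}\oplus R_{e''}\to S$ is injective.*
- **(G2)** *If $\Phi(x,a,b)=0$ for all $a,b$ of the other two colours located at $p$, then $x$ is a sum of vectors located outside $N[p]$.*
- **(G3)** *In every module, a codeword supported in a thin set comes from exactly one word supported in that set. The map from words to codewords is injective in colours 1 and 2. On $\hat Q_3(U)$ its kernel is $Z=\langle\delta_a\otimes y_a\rangle$.*
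- **(G4)** *If the first slot of a cocycle $G$ is full, then $G(M_i,M'_j,M''_l)=0$ whenever $i$ is far from both $j$ and $l$.*
- **(G5)** *For any two modules, $Q_M\otimes M'^*+M^*\otimes Q_{M'}=\operatorname{Hom}(M\otimes M',S)$.*
- **(G6)** *For a general two-dimensional $\Xi\subset S$, both (G1) and the case $Q_3(U_0)$ of (G3) remain true modulo $\Xi$.*

*Proof.* **(G1), (G2).** In (G1), a bounded number of freely chosen vectors must be independent. For (G2) in colour 1, choose $v\in V_p$ proportional to no $(y_a)_p$. The $20(d+1)+14$ relevant values $u(v,v)$ are free. In colour 2, fix nonzero $u\in U_p$ and $z\in W_p$. The $30(d+1)$ relevant values $u(y,z)$ are free. Both numbers are less than $36d$. Colour 3 is symmetric.

**A degenerate family.** Choose general subspaces $L_p\subset S$ of dimension $24d$. Two of them meet in dimension $12d$, and three meet in zero. Fix general $y_a$. Require the $(p,q)$ block of every form to take values in $L_p\cap L_q$, and all forms in $U_p$ to take values in $L_p$. This defines a linear family $\mathcal P^0\subset\mathcal P$, on which every codeword maps $M_p$ into $L_p$.

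Suppose we choose at most $24d$ general vectors, each in $L_p$ or in some $L_p\cap L_q$, using each $q$ a bounded number of times. They are then independent. This follows from Rado's criterion for independent representatives of a family of subspaces, because any two of the spaces $L_p\cap L_q$ span $L_p$.

**(G3), (G6).** Fix a thin set $\mathcal N$ and a colour, and take $U'=U$. We claim that the words vanishing outside $\mathcal N$ are exactly the words supported in $\mathcal N$, together with $Z$ in colour 3. This is an open condition, so one example in $\mathcal P^0$ suffices. Entries not mentioned below are zero.

*Colour 1.* Orient $\Gamma$ with all indegrees equal to $d/2$. Assign each basis word not supported in $\mathcal N$ to a vertex $r\notin\mathcal N$ in its support. Use the head of its edge, or its own vertex, whenever possible. Distribute the words assigned to $r$ evenly among the twenty forms of $U_r$. Give each form general allowed values on its words. A form receives $22.5d+O(1)\le24d$ words, so these values are independent. This proves the claim.

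*Colours 2 and 3.* Consider a basis form $u$ other than the $\delta_a$, and a group of words $u\otimes V_q$ not supported in $\mathcal N$. Put $r=q$ if $q\notin\mathcal N$. Otherwise choose $r\sim q$ in their support with $r\notin\mathcal N$. Make the $(q,r)$ block of $u$ the identity matrix times a general allowed vector. The $(r,q)$ block follows by symmetry.

Put $\delta_a=\sum_e\beta_{a,e}\xi_{a,e}$. Here $\xi_{a,pq}\in L_p\cap L_q$ is general, and $\beta_{a,pq}$ is a general scalar symmetric form on $V_p\oplus V_q$ killing the projection of $y_a$. Its kernel is a line, and its off-diagonal block is invertible.

At each $r\notin\mathcal N$, at most $23d+O(1)$ of the chosen vectors appear, so they are independent. Suppose a word vanishes outside $\mathcal N$. Then its components in the groups above are zero. In colour 3, its component $\delta_a\otimes v$ satisfies $\beta_{a,rq}(v,W_r)=0$ for all $r\notin\mathcal N$ and $q\sim r$. Since the complement of $\mathcal N$ is connected, $v$ agrees with a multiple of $y_a$ on the complement and on all its neighbours. In colour 2 the corresponding propagation acquires the signs $g_{rq}$, and going around a square forces the multiple to be zero. This proves the claim.

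No nonzero element of $Z$ has thin support, so (G3) holds for $U$. For a smaller $U'$, suppose that a word of $\hat Q_3(U')$ differs from a thinly supported word by $\sum c_a\delta_a\otimes y_a$. At a vertex outside the thin set, independence of the $(y_a)_p$ gives $c_a\delta_a\in B'$. So the thinly supported word also lies in $\hat Q_3(U')$.

If $\Xi$ meets every $L_p$ trivially, the claim holds modulo $\Xi$ on $\mathcal P^0$, hence generally. Property (G1) modulo a general $\Xi$ is immediate. This gives (G6).

**(G4).** Consider trilinear maps defined only on the triples with $i$ far from $j$ and $l$. For each slot, take the subspace of maps whose slices in that slot are restrictions of codewords. Where the claim above holds, these three subspaces have constant dimension. It suffices to show that their intersection is zero. This is an open condition, so we check it at a general point of $\mathcal P^0$.

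A map $G$ in the intersection has $G(M_i,M'_j,M''_l)\subset L_i\cap L_j\cap L_l$, which is zero for $j\ne l$. For $c\in M_i$ and $b\in M''_l$, the slice $G(c,\cdot,b)$ therefore comes from a word supported in $N[i]\cup\{l\}$. Its values at $l$ involve only the entries of $U_0$ belonging to at most two edges $lj$. These boundedly many entries are independent modulo $L_i$, because $L_l\cap L_j\to S/L_i$ is an isomorphism. The values also lie in $L_i$, so they vanish.

**(G5).** It suffices to treat $U$ with $Q_1$, and $V,W$ with $Q_2(U_0),Q_3(U_0)$. Write $S$ as a sum of $18d$ planes $\langle\sigma,\sigma'\rangle$. Given one plane and an ordered basis $x_1,\dots,x_n$ of a dual space, a *chain* is the list
$$x_a\sigma+x_{a+1}\sigma'\qquad(0\le a\le n,\quad x_0=x_{n+1}=0).$$
Modulo a chain in each of two factors,
$$x_ax'_b\sigma\equiv-x_{a+1}x'_b\sigma'\equiv x_{a+1}x'_{b-1}\sigma\equiv\dots\equiv0 .$$
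Surjectivity is an open condition. So it suffices to find a family in $\mathcal P$, with parameter $\tau\to0$, in which limits of rescaled codewords contain a chain for every plane on each of $U_p,V_p,W_p,B$.

- The $(p,p)$ blocks of the forms in $\bigoplus_{q\sim p}U_q$ are $20d$ arbitrary symmetric matrices. For each plane use one matrix, with $\sigma$ in positions $a+b=31$ and $\sigma'$ in positions $a+b=32$. Its rows give a chain except for $x_1\sigma'$. Permute the basis cyclically as the plane varies. The remaining $2d$ matrices, taken diagonal, supply the missing rows.
- Take the off-diagonal blocks of $U_0$ of order $\tau$. After division by $\tau$, the words on edges with head $p$ can be any $450d$ elements of $\operatorname{Hom}(U_p,S)$. Only $21\cdot18d$ are needed.
- Take the forms of $B$ block diagonal and of order $\tau^{-1}$. Use a separate vertex for each basis element of $\operatorname{Hom}(B,S)$. The vertex words multiplied by $\tau$ then span this space in the limit. ∎

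## 3. Cocycles

Assume that $U$ satisfies Proposition 1. By (G3), a codeword is determined by its values on local vectors. It is zero if it is supported at one vertex, or in $N[p]\cap N[q]$ with $p,q$ far. Uniqueness in (G3) also gives
$$m\in U,\quad 0\ne y\in V_q,\quad m(y,\cdot)\in Q_3(U')\quad\Longrightarrow\quad m\in U'.\tag{1}$$
Every statement in this section also holds with colours 2 and 3 exchanged.

**Lemma 2.** *Let $0\ne V'_p\subset V_p$ for every $p$. For each $y\in V'_p$, let $\omega(y)\in\hat Q_3(U')$ be supported in $N[p]$. Suppose that $z\,\omega(y)_e=y\,\omega(z)_e$ for every edge $e=pq$ and all $y\in V'_p$, $z\in V'_q$. Then $\omega(y)=uy$ for a single $u\in U'$.*

*Proof.* Unique factorization gives $\omega(y)_e=u_ey$ and $\omega(z)_e=u_ez$, with $u_e$ independent of $y,z$. The vertex parts show that the component of $u_e$ in $U_p\oplus B'$ depends only on $p$. So the $u_e$ glue. ∎

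For modules of different colours, define $M*M'$ as follows. It is $W$ for colours $1,2$, and $V$ for colours $1,3$. It is $U'\cap U''$ when the codes are $Q_2(U')$ and $Q_3(U'')$.

**Lemma 3.** *Let $M,M'$ have different colours, and let $m:M\times M'\to S$ be bilinear. Let $l$ be a vertex, or a symbol at infinite distance with $N[l]=\emptyset$. Suppose that:*

- *for $a\in M'_j$, the slice $m(\cdot,a)$ is a codeword supported in $N[j]\cup N[l]$;*
- *for $c\in M_i$ with $i\notin N[l]$, the slice $m(c,\cdot)$ is a codeword supported in $N[i]$.*

*Then there is a unique $x\in M*M'$, with zero component at $l$, such that $m(c,\cdot)=\Phi(c,\cdot,x)$ for all such $c$.*

*Proof.* Let $\omega(a)$ and $\omega'(c)$ be the words given by (G3). Take $i\notin N[l]$, $j\sim i$, $c\in M_i$ and $a\in M'_j$. The two expressions for $m(c,a)$ involve the edge $ij$ and at most two other edges at $i$. By (G1),
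$$c\,\bigl(\omega(a)^j+\omega(a)^{ij}\bigr)=a\,\bigl(\omega'(c)^i+\omega'(c)^{ij}\bigr).$$
The two brackets therefore equal $ax_{ij}$ and $cx_{ij}$, with $x_{ij}$ independent of $a,c$. Comparing vertex parts gives
$$x_{ij}=\beta_i+\alpha_j+\gamma_j,\qquad\gamma_j=\gamma'_i .$$
Here $\beta_i,\alpha_j$ are located at $i,j$, the elements $\gamma_j,\gamma'_i$ lie in $B$, and each depends only on its index. The $\gamma$'s are absent unless the third colour is 1.

Let $j$ have distance at least 3 from $l$. Computing $m$ on $M_j\times M'_j$ in both ways and applying (G2) gives
$$\alpha_j+\gamma_j+\sum_{i\sim j}\beta_i=\beta_j+\gamma'_j+\sum_{i\sim j}\alpha_i .$$
Such vertices $j$ form a connected set, and their neighbourhoods cover the complement of $N[l]$. Hence $\beta_i=\alpha_i$ outside $N[l]$, and all $\gamma'_i$ equal one element $\gamma\in M*M'$. Take $x=\gamma+\sum_{j\ne l}\alpha_j$. Uniqueness follows from (G2). ∎

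Call a cocycle *edge-supported* if it vanishes on every triple of local vectors containing a far pair.

**Lemma 4.** *Let $G$ be a cocycle.*

(a) *If the slots $M,M'$ are full and have different colours, then $G(a,b,c)=\Phi(a,b,\phi c)$ for a linear map $\phi:M''\to M*M'$.*

(b) *If all slots are full and $G\neq0$, then the colours are distinct and $G$ is a multiple of $\Phi$. Moreover, the module of colour 1 lies in the $*$-product of the other two.*

(c) *If $\psi\in\operatorname{End}W$ satisfies $Q_3(U_0)\circ\psi\subset Q_3(U)$, then $\psi$ is scalar.*

*Proof.* Suppose two slots are full, and insert into them vectors at far vertices $p,q$. By (G4), the resulting codeword is supported in $N[p]\cap N[q]$, so it is zero. Lemma 3 with $N[l]=\emptyset$ now gives (a).

In (b), the same observation shows that $G$ is edge-supported. Take nonproportional $a,b$ located at $p$, and $c$ located at $q\sim p$. Then $G(a,b,c)\in R_{pq}$ is divisible by each of $a,b,c$. It must vanish unless exactly one slot has colour 1. In the vanishing case, each slice $G(a,b,\cdot)$ is supported at $p$ and is zero. So $G=0$.

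If exactly one slot has colour 1, then (a) gives
$$G(u,y,y')=\Phi(u,y,\phi y')=\Phi(u,\phi'y,y').$$
Thus $y\cdot\phi y'=\phi'y\cdot y'$ in $\hat Q_1$. Far pairs show that $\phi,\phi'$ preserve locations. Adjacent pairs show that they act by scalars $\phi_p,\phi'_p$, and pairs at one vertex give $\phi_p=\phi'_p$.

If $y,y'$ have the same colour, then $\phi_q=g_{pq}\phi_p$, which forces $\phi=0$. Otherwise $\phi_q=\phi_p$, so $G$ is a multiple of $\Phi$. The inclusion follows from (1).

For (c), apply (b) to $(u,y,z)\mapsto u(y,\psi z)$ on $U_0\times V\times W$. ∎

**Lemma 5.** *Let $G$ be a cocycle with a full slot $W$, whose code is $Q_3(U'')$.*

(a) *If the other two modules $M,M'$ have colour 2, then*
$$G(y,y',z)=\phi'(y')(y,z)+\phi(y)(y',z)$$
*for linear maps $\phi':M'\to M*W$ and $\phi:M\to M'*W$.*

(b) *If the other two modules are $U'$ and $V$, with $U_0\subsetneq U'\subset U''$, then*
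$$G(u,y,z)=\phi(u)(y,z)+u(\psi y,z)$$
*for a linear map $\phi:U'\to U''$ and some $\psi\in\operatorname{End}V$.*

*Proof.* Insert a vector located at $l$ into either of the other two slots. By (G4), Lemma 3 applies to the resulting bilinear map. We can therefore subtract terms of the stated forms so that $G$ vanishes on local triples in which the $W$-argument is far from another argument. These terms are themselves cocycles with full $W$-slot.

For a far pair $p,q$ in the other two slots, the remaining codeword is now supported in $N[p]\cap N[q]$. So we may assume that $G$ is edge-supported.

(a) Fix an edge $e=pq$. For $y,y'$ located at its endpoints, let $\omega(y,y')$ be the part $\omega_e$ of the locally supported word for $G(y,y',\cdot)$. Let $z$ be located at the endpoint not containing $y'$. The cocycle condition for $y\otimes z-z\otimes y\in J$, together with (G1), gives
$$z\,\omega(y,y')\equiv y\,\omega(z,y')\pmod{y'}.$$
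For independent $y,y'$, it follows that $\omega(y,y')=uy+u'y'$. The same congruence shows that $u$ depends only on $y'$. By symmetry, $u'$ depends only on $y$. Hence
$$\omega(y,y')=\phi'(y')y+\phi(y)y',$$
with $\phi,\phi'$ linear on $V_p$ and on $V_q$.

For $y,y'$ at different endpoints this is an edge word. So $\phi,\phi'$ map $V_p$ into $U_p$. For $y,y'\in V_p$ it is the vertex part at $p$, so these maps do not depend on $e$. This proves (a).

(b) For far $y,z$, the codeword $G(\cdot,y,z)$ vanishes on $U_0$, hence on $U'$. For $u\in U'$ and $y\in V_p$, the slice $G(u,y,\cdot)$ therefore comes from a word $\omega(u,y)$ supported in $N[p]$. For $z\in V_q$ and $e=pq$, the cocycle condition gives
$$z\,\omega(u,y)_e-y\,\omega(u,z)_e=u_e\,\rho(y,z).$$
Here $\rho(y,z)\in V_pV_q$, and $u_e$ is the projection of $u$ to $U_p\oplus U_q\oplus B$.

Choose $0\ne b\in U'\cap B$ and extend it to a basis of $B$. Let $\psi y\in V_p$ be the coefficient of $b$ in $\omega(b,y)$. Then $\rho(y,z)=z\,\psi y-y\,\psi z$. Subtracting $u(\psi y,z)$ makes $\rho=0$, and Lemma 2 gives $\phi$. ∎

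## 4. Detecting deformations of the tensor

Fix a general $U_0$, and put $Q_0=Q_3(U_0)$. Let $\mathcal D$ be the space of linear maps $D:\mathcal E\to\mathcal B$ for which some $\rho:J\to\hat Q_1$ satisfies $(Dm)|_J=m\circ\rho$ for all $m$. Call $D$ *trivial* if
$$Dm=m(\psi\,\cdot,\cdot)+m(\cdot,\psi'\cdot)+\eta\circ m+\phi(m),$$
where $\psi,\psi',\eta$ are endomorphisms of $V,W,S$, and $\phi:\mathcal E\to U_0$ is linear.

We say that $D$ *passes the test* $(y,\delta)\in\Sigma$ if
$$(D\delta)(y,\cdot)\in Q_0+\delta(V,\cdot).$$
Trivial maps pass every test.

**Lemma 6.** *A map $D\in\mathcal D$ that passes a Zariski dense set of tests is trivial. Consequently, for a general list of $\dim\mathcal D$ tests, only trivial maps pass them all.*

*Proof.* Passing is a closed condition on the open set where $Q_0+\delta(V,\cdot)$ has maximal dimension. So $D$ passes all general tests. The second assertion follows from the first by imposing tests one at a time.

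*Step 1.* Fix a general $y$, and put $\mathcal E_y=\{\delta\in\mathcal E:\delta(y,\cdot)=0\}$. Choose a basis $\alpha_i$ of $y^\perp$ whose members are supported on edges of one spanning tree. The scalar form $\beta=\sum\alpha_i\otimes\alpha_i$ kills $J$ and has left kernel $ky$. For general $\delta,\delta'\in\mathcal E_y$, the map
$$(V/ky)^2\to\operatorname{Hom}(W,S)/Q_0,\qquad(v,v')\mapsto\delta(v,\cdot)+\delta'(v',\cdot),$$
is injective. Indeed, (G6) gives this for $\beta\xi,\beta\xi'$ with general $\xi,\xi'$.

Write $(D\delta)(y,\cdot)\equiv\delta(v_\delta,\cdot)$ modulo $Q_0$. Linearity and injectivity give $v_\delta=v_{\delta+\delta'}=v_{\delta'}$ in $V/ky$. Thus one vector $\dot y$ satisfies
$$(D\delta)(y,\cdot)\equiv\delta(\dot y,\cdot)\pmod{Q_0}\qquad\text{for all }\delta\in\mathcal E_y.\tag{2}$$

*Step 2.* Fix an edge $e=pq$ and put $E=V_p\oplus V_q$. Take general $\alpha\in E^*$ and $\xi\in S$, and put $m=D(\alpha\otimes\alpha\otimes\xi)$. By (2),
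$$m(y,\cdot)\in Q_0+k\alpha\xi\qquad\text{for all }y\in\alpha^\perp .$$
Modulo $\xi$, the form $m$ kills $J$. Put $V'_r=V_r\cap\alpha^\perp$ and $V'=\bigoplus V'_r$. By (G6) and Lemma 2, there is $u\in U_0$ such that $(m-u)(V',\cdot)\subset k\alpha\xi$.

By symmetry, $m-u$ vanishes modulo $\xi$ when its second argument lies in $V'$. For $y\in E\cap\alpha^\perp$, the $Q_0$-part of $(m-u)(y,\cdot)$ therefore vanishes on $V'$ modulo $\xi$. By (G6) it is an edge word, and then it is zero.

So $(m-u)(\alpha^\perp,\cdot)\subset k\alpha\xi$. Using symmetry modulo $\xi$ once more, we obtain
$$m\in U_0+T_{\alpha,\xi},\qquad T_{\alpha,\xi}=V^*\otimes\alpha\otimes\xi+\alpha\otimes W^*\otimes\xi+\alpha\otimes\alpha\otimes S.$$

*Step 3.* The values of an element of $T_{\alpha,\xi}$ span at most two dimensions. By (G1), $U_0\cap T_{\alpha,\xi}=0$ for all nonzero $\alpha,\xi$. So $U_0\oplus T$ is a subbundle of the trivial bundle $\mathcal B$ on $\mathbb P(E^*)\times\mathbb P(S)$, and $D$ defines a section of its twist by $\mathcal O(2,1)$. There is an exact sequence
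$$0\to\mathcal O^2\to V^*(1,0)\oplus W^*(1,0)\oplus S(0,1)\to T(2,1)\to0 .$$
Since $H^1(\mathcal O)=0$, there are linear maps with
$$D(\alpha\otimes\alpha\otimes\xi)=\phi_e(\alpha\otimes\alpha\otimes\xi)+\psi_e\alpha\otimes\alpha\otimes\xi+\alpha\otimes\psi'_e\alpha\otimes\xi+\alpha\otimes\alpha\otimes\eta_e\xi,$$
where $\phi_e$ takes values in $U_0$. The only ambiguity is the addition to $\psi_e,\psi'_e,\eta_e$ of scalars with sum zero. The same uniqueness holds when $\alpha$ is restricted to $V_p^*$.

*Step 4.* By this uniqueness, the $\phi_e$ glue and the $\eta_e$ can be made equal. For edges at $p$, the restrictions of $\psi_e$ to $V_p^*$ agree up to scalars, as do those of $\psi'_e$. After subtracting a trivial map, we may assume that $\phi_e=\eta_e=0$ and that $\psi_e=-\psi'_e$ acts on $V_p^*$ by a scalar $c_{e,p}$.

Apply (2) to all $\alpha\in E^*\cap y^\perp$. It gives $\dot y_p=(c_{e,p}+c_e)y_p$ at both endpoints of $e$, for some scalar $c_e$. So $c_{e,p}+c_e$ depends only on $p$, and $D$ is trivial. ∎

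## 5. The configuration

Put $R=\mathcal E/U_0$. *Points* and *lines* are subspaces of $R$ of dimensions 1 and 2. Choose a general list of tests $(y_a,\delta_a)$ as in Lemma 6, and general forms $m_1,m_2,m_3$. The classes of $m_1,m_2,m_3,m_1+m_2+m_3$ form a projective frame of a plane $\Pi$. Call these four classes and the classes of the $\delta_a$ the *targets*.

Choose a general basis $e_1,\dots,e_n$ of $R$. Scale each target as $v=e_1+\sum_{i\ge2}c_ie_i$. Put $v_j=e_1+\sum_{i=2}^jc_ie_i$ and $v'_j=v_j-e_1$.

Each coordinate $c$ is a simple root of some $f_1-f_2$, where $f_1,f_2$ have nonnegative integer coefficients. Let $K\subset k$ be the finite set consisting of $0$, $1$, all these coordinates, and all intermediate results in computing $f_1(c),f_2(c)$ from $1,c$ by addition and multiplication.

The configuration $\mathcal C_0$ consists of the following, for $3\le j\le n$:

- the points $e_1+ae_2+be_j$, $e_2+ae_j$ and $e_j$, with $a,b\in K$, and all lines in $\langle e_1,e_2,e_j\rangle$ containing three of them;
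- for each target $v$, the points $v_j,v'_j$ and the four lines through
$$\{v_{j-1},e_j,v_j\},\quad\{v'_{j-1},e_1+c_je_j,v_j\},\quad\{v_j,e_1,v'_j\},\quad\{v'_{j-1},e_j,v'_j\}.$$

Every target is a point of $\mathcal C_0$.

**Lemma 7.** *Every first-order deformation of $\mathcal C_0$ preserving the point–line incidences is induced by $\operatorname{End}R$.*

*Proof.* Using $\operatorname{End}R$, we may fix all $e_i$ and $e_1+e_i$. A line through two fixed points is fixed, and so is the intersection of two fixed lines. Thus $e_1+e_2+e_j$ and $e_2+e_j$ are fixed.

Write $(a,b)$ for $e_1+ae_2+be_j$. The lines through $e_2$ and $e_j$, together with the diagonal, show that $(a,b)$ moves to $(a+\epsilon\partial a,b+\epsilon\partial b)$ for one function $\partial:K\to k$. Consider the collinear triples
$$(0,b),\ (a,a+b),\ e_2+e_j\qquad\text{and}\qquad(0,0),\ (1,b),\ (a,ab).$$
They give the sum and product rules for $\partial$. Hence $(f_1-f_2)'(c)\,\partial c=0$ for every coordinate $c$, and so $\partial=0$. The points $e_2+ae_j$ are then fixed. Induction on $j$ fixes $v_j$ and $v'_j$. ∎

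Let $\mathcal C=\mathcal C_0\cup\mathcal C_1$. For Theorem A, $\mathcal C_1$ is empty. For Theorem B, it will be a configuration in $\Pi$. In both cases the incidence graph is connected, and every line contains at least three points of $\mathcal C$.

**Any three members of $\mathcal C$ lie in $U/U_0$ for some $U$ satisfying Proposition 1.** Indeed, they lie in the span of $\Pi$, three of the $\delta_a$, and at most eight vectors of the forms $e_1,e_2,e_j,v_{j-1}$. Consider the subgroup of $GL(R)$ fixing $\Pi$ and these $\delta_a$ pointwise. It acts transitively on the 14-dimensional subspaces containing them, and the construction is equivariant in the basis. So the assertion holds for a dense constructible set of bases. There are only finitely many triples to consider.

We may therefore apply §§2–3 to any three members at once.

## 6. The algebra and its nonzero degrees

List every member of $\mathcal C$ **twice**, as $N_\lambda=U_\lambda/U_0$ for $\lambda\in\Lambda$. The two indices of one member are *twins*. Introduce the following modules, called *summands*:

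- $V_\lambda=V$, with code $Q_2(U_\lambda)$;
- $W_\mu=W$, with code $Q_3(U_\mu)$;
- $U_{\lambda\mu}=U_\lambda\cap U_\mu$, for each ordered pair with $N_\lambda\cap N_\mu\ne0$.

Let $\mathbb V$ be their direct sum, and $\mathbb V_p$ its part located at $p$. Call the triples $(U_{\lambda\mu},V_\lambda,W_\mu)$ *triangles*. Let $F:\operatorname{Sym}^3\mathbb V\to S$ equal $\Phi$ on each triangle and zero on all other triples of summands. Define
$$A=k\oplus\mathbb V\oplus A_2\oplus S,\qquad A_2=\bigoplus_hQ_h\subset\operatorname{Hom}(\mathbb V,S),$$
where $h$ runs over the summands. The products are $ab=F(a,b,\cdot)$ and $abc=F(a,b,c)$.

The algebra $A$ is generated by $\mathbb V$ and has socle $S$. Write $A=P/I$ with $P=\operatorname{Sym}\mathbb V$.

**Proposition 8.** *$T^1(A)$ is concentrated in degree 0.*

*Proof.* Let $\varphi\in\operatorname{Hom}_P(I,A)$ be homogeneous.

**Positive degrees.** In degree at least 2, $\varphi=0$. In degree 1, extend $\varphi:I_2\to S$ to a symmetric bilinear map on $\mathbb V$. By (G5), this map has the form $\theta(a)b+\theta'(b)a$ with $\theta,\theta':\mathbb V\to A_2$. The derivation $(\theta+\theta')/2$ induces $\varphi$.

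**Negative degrees.** It suffices to make $\varphi$ vanish on all products of two vectors of one colour. The ideal $I$ is graded by colours, and the remaining generators have degree at most 1 in each colour. For a quadratic one, $\varphi(f)$ is then killed by two colours, so it is zero by (G2). For a cubic one, $\varphi(f)$ lies in the socle and has degree less than 3, so it is zero.

We use the identity
$$c\,\varphi(ab)=a\,\varphi(cb)\qquad(ab,cb\in I).\tag{3}$$
In degrees at most $-2$, it gives the required vanishing at once. Assume that $\varphi$ has degree $-1$.

Call two distinct summands *linked* if they lie in a common triangle. That triangle is then unique. Also, $h$ is the only summand linked to both other members of a triangle containing $h$.

*Far pairs.* Let $a\in\mathbb V_p$ and $b\in\mathbb V_q$, with $p,q$ far. If $c\in\mathbb V_r$ with $r$ far from both, the common value in (3) is supported in $N[r]\cap N[p]$ and vanishes. By (G2),
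$$\varphi(ab)=\theta_b(a)+\theta_a(b),\qquad\theta_b(a)\in\mathbb V_p .$$
Equation (3) gives $c\,\theta_b(a)=a\,\theta_b(c)$ for $a,c$ far from $q$.

Let $a\in h_p$ and $h'\neq h$. Choose a triangle $\{h',h'',h'''\}$ with $h'''$ not linked to $h$. Take $c\in h''_p$ and project to $Q_{h'''}$. By (G2), $\theta_b(a)$ has no $h'$-component. So $\theta_b$ preserves summands.

Now apply the identity to linked summands, at adjacent and at equal vertices. By connectedness, $\theta_b$ is a single scalar $\partial b$. Subtracting the derivation $\partial$ makes $\varphi$ zero on far pairs.

For $f\in I_2\cap\mathbb V_p\mathbb V$, all vectors far from $p$ now kill $\varphi(f)$. Hence $\varphi(f)\in\mathbb V_p$. In particular,
$$\varphi(I_2\cap\mathbb V_p\mathbb V_q)=0\qquad(p\ne q).\tag{4}$$

*Distinct summands.* Let $a\in h_p$ and $b\in h^0$, with $h^0$ not linked to $h$. Take $c$ at a vertex adjacent to $p$, in any summand not linked to $h$. By (3) and (4), $c\,\varphi(ab)=0$. Therefore $\varphi(ab)\in h_p$. If $b$ is local and $h\ne h^0$, symmetry gives $\varphi(ab)=0$.

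Let $b\in U_{\lambda\mu}$. Because of the twins, the summands outside the triangle of $b$ are connected under linking. As before, $a\mapsto\varphi(ab)$ is a single scalar on their local vectors. This scalar vanishes for $b\in U_0$. Subtract the corresponding derivation, which does not affect (4).

Suppose $a,b$ lie in distinct summands of colour 1. By (3), $\varphi(ab)$ is now killed by all local vectors of at least two colours, so it is zero. Thus $\varphi$ vanishes on products of distinct summands of one colour.

*One summand.* Let $a,b\in h$. Choose a triangle $\{h,h',h''\}$ with $h''$ of colour 2 or 3. Replace the index not belonging to $h''$ by its twin. For $c\in h'$ this gives a relation $f=ac-\tilde a\tilde c\in I_2$, and
$$c\,\varphi(ab)=b\,\varphi(f).$$
If $a\in h_p$, take $c$ at an adjacent vertex. Then (4) and $\varphi(ab)\in h_p$ give $\varphi(ab)=0$.

It remains to treat arbitrary $a,b$ in a summand of colour 1. By the cases already proved, $\varphi(f)$ is killed by all local vectors of two colours, so it is zero. Hence both summands linked to $h$ kill $\varphi(ab)$. The other summands of colours 2 and 3 kill it by (3). So $\varphi(ab)=0$. ∎

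## 7. Degree zero

Let $\varphi$ have degree 0, and extend $\varphi|_{I_3}$ to a map $G:\operatorname{Sym}^3\mathbb V\to S$. Then
$$G(f,\cdot)=\varphi(f)\in A_2\qquad(f\in I_2).\tag{5}$$
In particular, $G$ is a cocycle on each triple of summands.

A *trivial change* adds to $G$ a map
$$F(\theta a,b,c)+F(a,\theta b,c)+F(a,b,\theta c)+\eta F(a,b,c),$$
with $\theta\in\operatorname{End}\mathbb V$ and $\eta\in\operatorname{End}S$. It does not alter the class in $T^1(A)$.

**Proposition 9.** *After a trivial change, $G$ is supported on the triangles.*

*Proof.* By (5), the class of $G(f,\cdot)$ modulo $A_2$ depends only on the image of $f\in P_2$ in $A_2$. This defines maps
$$\varepsilon_{h,h'}:Q_h\to\operatorname{Hom}(h',S)/Q_{h'} .$$
A trivial change by $\theta:h'\to h$ adds the map $q\mapsto q\circ\theta$ to $\varepsilon_{h,h'}$, and leaves the other $\varepsilon$'s unchanged. We first remove all $\varepsilon_{h,h'}$ with $h\ne h'$.

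*Case 1: $h=W_\mu$, and $h'$ has colour 1 or 2.* Choose $\lambda$ equal to $\mu$ or its twin, so that $h'$ is linked to neither $U_{\lambda\mu}$ nor $V_\lambda$. On $(U_{\lambda\mu},V_\lambda,h')$ the first two slots are full. Their products span $Q_h$, so Lemma 4(a) removes $\varepsilon_{h,h'}$.

*Case 2: $h=W_\mu$ and $h'=W_\beta$, with $\beta\ne\mu$.* On each triple $(U_{\lambda\mu},V_\lambda,W_\beta)$ the $V$-slot is full. Lemma 5(b) gives
$$G(u,y,z)=\phi_\lambda(u)(y,z)+u(y,\psi_\lambda z),\qquad\phi_\lambda:U_{\lambda\mu}\to U_\lambda .$$
The products $uy$ in the triangles $(\lambda,\mu)$ and $(\mu,\mu)$ agree in $A$. By (5), the corresponding slices differ by an element of $Q_3(U_\beta)$. Lemma 4(c) shows that $\psi_\lambda-\psi_\mu$ is scalar, and we absorb this scalar into $\phi_\lambda$. Then (1) gives
$$\phi_\mu(U_{\lambda\mu})\subset U_\lambda+U_\beta .$$
Applying (1) to far pairs $u,y$ also gives $\phi_\mu(U_0)\subset U_\beta$.

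The induced map $N_\mu\to N_\mu/(N_\mu\cap N_\beta)$ is a multiple $c$ of the projection:

- if $N_\mu$ is a point, this is clear;
- if it is a line meeting $N_\beta$, take $\lambda=\beta$;
- otherwise the map preserves three distinct points of $N_\mu$.

Thus $\varepsilon_{h,h'}(q)=q\circ(\psi_\mu+c)$, and we remove it. The cases $h=V_\lambda$ are symmetric to Cases 1 and 2.

*Case 3: $h=U_{\lambda\mu}$.* Consider $(h',V_\lambda,W_\mu)$. If $h'$ has colour 1, the last two slots are full by the previous cases, and Lemma 4(a) applies. Otherwise Lemma 5(a) applies. Both give the required map $h'\to U_\lambda\cap U_\mu=h$.

Now every triple that is not a triangle has three full slots. By Lemma 4(b), $G$ can be nonzero on it only if it is $(U_{\alpha\beta},V_\lambda,W_\mu)$ with $U_{\alpha\beta}\subset U_{\lambda\mu}$. In that case $G$ is a multiple of $\Phi$. A multiple of this inclusion removes it and changes no other triple. ∎

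View the remaining components as maps $G_{\lambda\mu}:U_{\lambda\mu}\to\mathcal B$, and put $D_\lambda=G_{\lambda\lambda}$. Call $\lambda$ *fixed* if $N_\lambda\in\mathcal C_0$. By (5), the following conditions hold with $\Delta=\Delta'=0$.

**(i)** The map $H=G_{\lambda\mu}-D_\mu+\Delta$ has all its $W$-slices in $Q_3(U_\mu)$. The map $H'=G_{\lambda\mu}-D_\lambda+\Delta'$ has all its $V$-slices in $Q_2(U_\lambda)$.

**(ii)** If $U_\lambda=U_0+k\delta_a$, then $D_\lambda(\delta_a)(y_a,\cdot)\in Q_3(U_\lambda)$.

For use in §8 we allow, for each pair $(\lambda,\mu)$, arbitrary linear maps $\Delta,\Delta':U_{\lambda\mu}/U_0\to\mathcal E$. We require them to be zero when both indices are fixed. Such maps are cocycles.

**Proposition 10.** *Let $G_{\lambda\mu}$ be cocycles satisfying (i) and (ii). After a trivial change preserving the summands:*

- *each $D_\lambda$ kills $U_0$ and takes values in $\mathcal E$;*
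- *$D_\lambda=0$ for fixed $\lambda$;*
- *$H$ takes values in $U_\mu$, and $H'$ takes values in $U_\lambda$.*

*Proof.* Such changes preserve (i) and (ii). Apply Lemma 5(b), using the code of $U_\lambda+U_\mu$ in the slot that is not known to be full. It gives
$$H(u)=\phi(u)+u(\psi\,\cdot,\cdot),\qquad H'(u)=\phi'(u)+u(\cdot,\psi'\cdot),\tag{6}$$
where $\phi,\phi'$ take values in $U_\mu,U_\lambda$ respectively. On $U_0$ we have $D_\lambda-D_\mu=H-H'$.

For each $p$, choose a nonzero $z\in W$ located far from $p$, and a functional $\zeta$ with $\zeta(z)=1$. For $u\in U_p$, the slice $D_\lambda(u)(\cdot,z)$ is a codeword. By (G3), it has a class in
$$Q_2(U_\lambda)/Q_2(U_0)=N_\lambda\otimes W .$$
Contracting with $\zeta$ defines a map $\nu_\lambda:U_0\to N_\lambda$. Use $\operatorname{End}U_{\lambda\lambda}$ to make every $\nu_\lambda$ zero. Applying the same operation to (6) gives $(\phi-\phi')(U_0)\subset U_0$.

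By connectedness, the restrictions $D_\lambda|_{U_0}$ now differ only by endomorphisms of $U_0,V,W$. A trivial change makes them all equal. Then $H=H'$ on $U_0$, so Lemma 4(c) shows that $\psi,\psi'$ in (6) are scalars. This proves the third assertion.

Since $D_\lambda$ is a cocycle, we have $D_\lambda(u)|_J=u\circ\rho$ for some $\rho:J\to\hat Q_1$. The restriction to $U_0$ determines $\rho$, so $\rho$ is independent of $\lambda$. Extend the common restriction to some $D^*\in\mathcal D$ with this $\rho$.

Each $D_\lambda-D^*$ kills $U_0$ and takes values in $\mathcal E$. By the third assertion, these maps define a first-order deformation of $\mathcal C_0$ preserving incidences. By Lemma 7, we can alter $D^*$ by a map $R\to\mathcal E$ to obtain $D\in\mathcal D$ with
$$(D_\lambda-D)(U_\lambda)\subset U_\lambda\qquad\text{for all fixed }\lambda .$$
By (ii), $D$ passes all the chosen tests. So $D$ is trivial by Lemma 6.

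Subtracting $D$ from every $G_{\lambda\mu}$ is a trivial change, and it gives the first assertion. A last change in the spaces $\operatorname{End}U_{\lambda\lambda}$ gives the second. ∎

**Proof of Theorem A.** Take $\mathcal C=\mathcal C_0$. By Proposition 8, only degree 0 remains. By Propositions 9 and 10, we may assume that $G$ is supported on the triangles and that all $D_\lambda=0$. Then $G_{\lambda\mu}=H=H'$ takes values in $U_\lambda\cap U_\mu$. It is an endomorphism of $U_{\lambda\mu}$, so a trivial change removes it. Hence $T^1(A)=0$. ∎

## 8. Proof of Theorem B

We use the Mnëv–Sturmfels theorem for schemes, due to Lee and Vakil [LV]. It states that every singularity type of finite type over $\mathbb Z$ occurs on an *incidence scheme*. Such a scheme parametrizes distinct marked points and lines in $\mathbb P^2$, subject to these conditions:

- four of the points form the standard frame;
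- all incidences and non-incidences are prescribed;
- any two lines meet in a marked point;
- each line contains at least three marked points.

Their construction includes the lines joining the frame points [LV, §2.2].

Spread $Y$ out over $\mathbb Z$, apply this theorem, and base change to $k$. We obtain a $k$-point of an incidence scheme whose complete local ring $\mathcal O$ agrees with $\widehat{\mathcal O}_{Y,y}$ up to power series variables. Discard any marked point lying on no line, which only removes such variables. Place the configuration in $\Pi$ using the chosen frame, and call it $\mathcal C_1$. We prove that the resulting algebra $A$ has $\mathcal R\cong\mathcal O$.

**A family over $\mathcal O$.** Members of $\mathcal C_0$ meet $\Pi$ only in frame points. To see this, let $x\in\Pi\cap\langle e_1,e_2,e_j,v_{j-1}\rangle$. Its coordinates beyond $j$ vanish, and its coordinates $3,\dots,j-1$ are proportional to those of $v$. One of these ranges has at least four indices. Any four coordinates are jointly injective on $\Pi+kv$, so $x\in kv$.

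All nonzero intersections $N_\lambda\cap N_\mu$ therefore persist over $\mathcal O$. The codes have constant rank: by (G3), words of colour 1 and words belonging to members of $\mathcal C_1$ inject into their codes. So the construction of §6 gives a flat deformation of $A$ over $\mathcal O$, and a map $\operatorname{Spf}\mathcal O\to\operatorname{Spf}\mathcal R$.

**This map is injective on tangent spaces.** A tangent vector gives maps $G_{\lambda\mu}$ vanishing on $U_0$. Suppose it induces the trivial deformation. Then
$$G_{\lambda\mu}(u)=\phi_{\lambda\mu}(u)+u(\psi_\lambda\cdot,\cdot)+u(\cdot,\psi'_\mu\cdot)+\eta u,\qquad\phi_{\lambda\mu}\in\operatorname{End}U_{\lambda\mu}.$$
Restrict to $U_0$ and apply Lemma 4(c). All $\psi_\lambda$ agree up to scalars, and so do all $\psi'_\mu$. The motion of $\mathcal C$ is therefore induced by a single linear map. It fixes the frame, so it fixes $\Pi$ pointwise. The tangent vector is zero.

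**The miniversal deformation comes from this family.** Let a torus act on $A$ with independent weights $a_\lambda,b_\mu,c$ on $V_\lambda,W_\mu,S$, and with weight $c-a_\lambda-b_\mu$ on $U_{\lambda\mu}$. By Propositions 8 and 9, it acts trivially on $T^1(A)$.

The miniversal deformation can be made equivariant for a linearly reductive group [R]. Our torus then acts trivially on $\mathcal R$. So this deformation is graded and is given by a tensor supported on the triangles. Its degree-two part is a direct summand of $\operatorname{Hom}(\mathbb V,S)\otimes\mathcal R$.

Let $C'\to C$ be a small extension of Artinian quotients of $\mathcal R$, with kernel $k\epsilon$. Suppose that the tensor over $C$ is induced from $\mathcal O$. Its components are embeddings $\iota_{\lambda\mu}:U_{\lambda\mu}\otimes C\to\mathcal E\otimes C$. We may take them to be the identity on $U_0$, and constant for fixed pairs. Choose lifts $\iota'_{\lambda\mu}$ with the same properties, and write the tensor over $C'$ as
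$$F'_{\lambda\mu}=\iota'_{\lambda\mu}+\epsilon G_{\lambda\mu}.$$

A slice of $F'$ that vanishes over $C$ lies in $\epsilon A_2$. Hence the $G_{\lambda\mu}$ are cocycles and satisfy (ii).

Write $\iota_{\lambda\mu}=\iota_{\mu\mu}j$. Lift $j$ to a map $j'$ that is the identity on $U_0$ and is constant for fixed pairs. Then
$$F'_{\lambda\mu}-F'_{\mu\mu}j'=\epsilon H,\qquad\text{where}\quad\epsilon\Delta=\iota'_{\lambda\mu}-\iota'_{\mu\mu}j'.$$
This identity and its mirror image give (i).

Apply Proposition 10. After a change of coordinates that is trivial over $C$, the images $\tilde U_\lambda$ of the $F'_{\lambda\lambda}$ lie in $\mathcal E\otimes C'$ and contain $U_0\otimes C'$. They are constant for fixed $\lambda$. The image of $F'_{\lambda\mu}$ lies in $\tilde U_\lambda\cap\tilde U_\mu$. Thus twins agree, and all incidences persist.

The deformed $\mathcal C_1$ stays in $\Pi$. The lines joining frame points do so, every other line meets them in at least two distinct marked points, and every marked point lies on a line. We have therefore lifted our point of the incidence scheme to $C'$, and the lift induces $F'$.

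By induction we obtain a map $\operatorname{Spf}\mathcal R\to\operatorname{Spf}\mathcal O$ inducing the miniversal deformation. Its composite with $\operatorname{Spf}\mathcal O\to\operatorname{Spf}\mathcal R$ is an automorphism, by miniversality. The latter map is a closed immersion, since it is injective on tangent spaces. Hence $\mathcal R\cong\mathcal O$. ∎
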